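# Realization spaces of simplicial 4-polytopes are universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonempty open primary semialgebraic set defined over $\mathbb Z$ is stably equivalent to the realization space of a *simplicial* 4-polytope. The same holds in every fixed dimension $d\ge4$. It follows that polytopality of simplicial 3-spheres is $\exists\mathbb R$-complete. We also show that recognizing Delaunay triangulations in $\mathbb R^3$ is $\exists\mathbb R$-complete.

## 1. Introduction

Let $\Sigma$ be a simplicial $(d-1)$-sphere. Its *realization space* $\mathcal R(\Sigma)$ is the set of labelled $d$-polytopes with boundary complex $\Sigma$, modulo affine maps. As in [RZ], we form the quotient by fixing an affine basis: a facet and one further vertex are placed at the origin and the unit vectors.

### Previous results

- Richter-Gebert [R, RZ] proved that every primary semialgebraic set over $\mathbb Z$ is stably equivalent to the realization space of a 4-polytope. His construction depends on coplanarities forced by facets that are not simplices.
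- Universality for simplicial polytopes was stated by Mnëv [M], and the proof was completed by Adiprasito and Padrol [AP]. There the dimension grows with the semialgebraic set.
- For simplicial polytopes of fixed dimension, only particular examples were known. These include a 4-polytope with disconnected realization space [BEK, BG] and recent examples with noncontractible realization spaces in dimensions $d\ge5$ [HY].
- Adiprasito, Padrol and Theran [APT] proved $\exists\mathbb R$-completeness, and universality up to homotopy retracts, for inscribed simplicial polytopes and Delaunay triangulations. Again the dimension is unbounded.

Ziegler [Z] posed universality for simplicial 4-polytopes as a challenge problem; see also [AP] and [SCM, CG69]. Even NP-hardness of the simplicial Steinitz problem in fixed dimension is listed as open in [KP].

### New results

Polynomials are given as sums of monomials, with binary coefficients and unary exponents.

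**Theorem 1.** *Fix $d\ge4$. Given integer polynomials $\Phi_1,\dots,\Phi_r$, one can compute in polynomial time a simplicial $(d-1)$-sphere $\Sigma$ such that $\mathcal R(\Sigma)$ is stably equivalent, and homotopy equivalent, to*
$$V=\{w:\Phi_1(w)>0,\dots,\Phi_r(w)>0\}.$$
*In particular, $\Sigma$ is polytopal if and only if $V\neq\emptyset$.*

Realization spaces of simplicial polytopes are open, so the theorem cannot be extended to all primary sets.

**Corollary 2.** *Fix $d\ge 4$.*

1. *Every finite simplicial complex is homotopy equivalent to the realization space of a simplicial $d$-polytope.*
2. *Deciding whether a simplicial $(d-1)$-sphere is polytopal is $\exists\mathbb R$-complete, and in particular NP-hard.*
3. *There are $c>0$ and simplicial $d$-polytopes with arbitrarily large vertex number $N$ such that every integer realization has a coordinate of absolute value at least $2^{2^{cN}}$.*

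**Theorem 3.** *For $d=4$, the set $V$ is a homotopy retract of the space of inscribed realizations of $\Sigma$. Deciding whether a simplicial 3-sphere has an inscribed realization is $\exists\mathbb R$-complete. So is deciding whether a simplicial complex is the Delaunay triangulation of a point set in $\mathbb R^3$.*

We do not settle the stronger conjectures that universality holds for *neighborly* 4-polytopes [AP], or that Delaunay realization spaces in $\mathbb R^3$ attain all homotopy types exactly [APT].

### Method

We encode $V$ by inequalities on a convex polygon (Sections 3 and 4). This polygon becomes the edge figure of an edge $uv$, and the rest of the polytope records a sequence of flips of its triangulations (Section 5). A gadget with three vertices forces one inequality and imposes no further restriction (Section 6).

Several ingredients have precedents. Storing variables in a polygon is an idea of [R], and using an edge figure was suggested in [AP]. Splitting polynomials into gates goes back to [M, Sho]. Outside the gadgets, our vertices are added as in Shemer's sewing construction [She]. Section 8 adapts the use of placing triangulations in [GP, APT].

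## 2. Conventions

We write $[k]=\{1,\dots,k\}$ and denote unions of labels and faces by juxtaposition.

**Stable equivalence.** A rational function over $\mathbb Q$ is *regular* on a set if its denominator has no zero there. A *coordinate change* is a bijection that is regular in both directions. An *extension* of $U$ is a set
$$W=\{(\zeta,\zeta'):\zeta\in U,\ \varphi_1(\zeta,\zeta')>0,\dots,\varphi_q(\zeta,\zeta')>0\},$$
where each $\varphi_i$ is affine in $\zeta'$ with coefficients regular on $U$, and every fibre over $U$ is nonempty. Let $\approx$ be the equivalence relation generated by these two operations.

The relation $\approx$ implies stable equivalence in the sense of [RZ]. Indeed, clear denominators by their squares and homogenize $\zeta'$ with a new positive variable. The resulting set is rationally equivalent to $W\times\mathbb R_{>0}$ and projects stably onto $U$.

It also implies homotopy equivalence. An extension has locally constant local sections, because the inequalities are strict. A partition of unity gives a global section, and the convex fibres contract onto it. We therefore do not depend on the finer points of the definition discussed in [Ve].

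We often build a set by successive extensions. Along the way we may impose any additional inequalities that hold on the final set.

**Cones.** In a vector configuration in $\mathbb R^{d+1}$, call a $d$-subset a *facet* if it is independent and all other vectors lie strictly on one side of its span. A configuration *realizes* $\Sigma$ if every facet of $\Sigma$ is a facet in this sense.

In that case the sum of the facet functionals is positive on all the vectors, so they span the cone over a polytope. The polytope has no other facets, since every ridge of $\Sigma$ lies in two facets of $\Sigma$ and the dual graph of a polytope is connected.

Let $\mathcal C(\Sigma)$ be the set of realizations in which a facet and one further vertex form a fixed rational basis. Different choices differ by coordinate changes. Adjoining a linear functional that is positive on all the vectors is an extension of $\mathcal C(\Sigma)$. Dividing each vector by its value identifies this extension with the product of $\mathcal R(\Sigma)$ and an open orthant. Hence
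$$\mathcal R(\Sigma)\approx\mathcal C(\Sigma).\tag{1}$$

**Polygons.** A *polygon* is a cyclically ordered family of vectors $p_i\in\mathbb R^3$ in which all cyclically ordered triples have determinants of the same nonzero sign. Equivalently, the vectors span the cone over a convex polygon with that vertex order.

Inserting a new vector between neighbours $a,b$ is an extension. The new vector can be chosen arbitrarily close to $p_a$: take $p_a+\epsilon p_b-\epsilon^2p_c$, where $c$ is any third vertex.

## 3. From polynomials to staircases

A *program* on $n$ lines is a finite sequence of *moves* $\mathsf X,\mathsf Y$ and *tests* $\mathsf A_j,\mathsf B_j$, where $j\in[n]$. A test has *corner* $(i,l)$ if it is preceded by $i$ moves $\mathsf X$ and $l$ moves $\mathsf Y$. We require:

- **(P1)** Every corner has $i,l\ge1$. The last move before an $\mathsf A$-test is $\mathsf Y$, and the last move before a $\mathsf B$-test is $\mathsf X$.
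- **(P2)** The program ends with $\mathsf A_1\cdots\mathsf A_n\,\mathsf{XYX}\,\mathsf B_1\cdots\mathsf B_n$.

Let $I$ and $K$ be the total numbers of moves $\mathsf X$ and $\mathsf Y$. The *solution space* $\mathcal S$ consists of numbers and lines
$$X_0<\dots<X_I,\qquad Y_0<\dots<Y_K,\qquad \ell_j(X)=m_jX+\kappa_j,\quad 0<m_1<\dots<m_n,$$
that pass all tests. At the corner $(i,l)$, the test $\mathsf A_j$ ("above") demands $\ell_j(X_i)>Y_l$. The test $\mathsf B_j$ ("below") demands $\ell_j(X_i)<Y_l$.

**Proposition 4.** *A program with $\mathcal S\approx V$ can be computed in polynomial time.*

*Proof.* **Step 1: bilinear inequalities.** Write each variable as a difference of two positive variables. This is an extension. Each inequality becomes $Q<P$, where $P,Q$ are formulas in $+$, $\times$, $1$ and positive variables.

These formulas have polynomial size. Write coefficients by Horner's rule. Split a product of $q$ differences into halves and use
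$$(P_1-Q_1)(P_2-Q_2)=(P_1P_2+Q_1Q_2)-(P_1Q_2+Q_1P_2),$$
which gives size $O(q^2)$.

We may replace one occurrence of a subformula $E$ by a new variable $\zeta$. We add $\zeta>E$ if the occurrence is in $Q$, and $0<\zeta<E$ if it is in $P$. The modified formula is affine and increasing in $\zeta$. So the new system implies the old one, and is solved by suitable $\zeta$ close to $E$. This is an extension.

Use this operation to remove the gates one at a time, innermost first. Before removing a product, replace one of its factors by a variable of a second kind, denoted $\eta$. Denote all other variables by $\xi$. In the end each inequality compares two expressions of the forms $\xi$, $\eta$, $\xi+\xi'$, $\xi\eta$, where $1$ may stand in place of a $\xi$.

Homogenize the two kinds of variables with new positive variables $\xi_0,\eta_0$. Now all variables are positive, and each remaining condition says that a sum of at most three terms $\pm\xi\eta$ is positive. If such a form is identically zero, replace it by the equally unsatisfiable form $-\xi_0\eta_0$.

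**Step 2: closed walks.** Write the $\xi$'s as the consecutive differences of an increasing sequence of variables $X_i$. Write the $\eta$'s as those of an increasing sequence $m_j$. This adds a factor $\mathbb R^2$.

In the complete bipartite graph on these variables, give the step $m_j\to X_i$ weight $-m_jX_i$ and the reverse step weight $m_jX_i$. A closed walk $m_{j_1},X_{i_1},m_{j_2},X_{i_2},\dots$ then has weight
$$\sum_q (m_{j_{q+1}}-m_{j_q})X_{i_q}.\tag{2}$$
Each term $\pm\xi\eta$ is the weight of a 4-cycle. Join such cycles by paths traversed in both directions, and cancel immediate reversals cyclically. Each of our forms becomes the weight of a closed walk of bounded length with $i_q\ne i_{q+1}$ and $j_q\ne j_{q+1}$.

**Step 3: disjoint cycles.** The coefficient of each occurrence of $X_i$ in (2) has a sign fixed by the ordering. Replace that occurrence by a new variable, required to be smaller than $X_i$ if the coefficient is positive and larger otherwise. Impose a total order in which each $X_i$ and its copies form a consecutive block.

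The new inequalities are affine in the copies and imply the old ones. They hold for correctly ordered copies close to the originals. So this is an extension. Then do the same for the $m_j$.

After renaming, we have variables $X_1<\dots<X_M$ and $m_1<\dots<m_n$, together with vertex-disjoint cycles whose weights must be positive. The weights depend on the slopes only through $\bar m_j=m_j-m_1$. Drop the free variable $m_1$, and adjoin variables $X_0<X_1$ and $X_M<X_{M+1}<X_{M+2}<X_{M+3}$. Call the resulting set $U$.

**Step 4: the program.** For $i=1,\dots,M$, write $\mathsf{YX}\,\mathsf B_j\,\mathsf Y\,\mathsf A_{j'}$ if a cycle contains $m_j\to X_i\to m_{j'}$, and write $\mathsf{YXY}$ otherwise. Append $\mathsf{XY}$ and the ending in (P2).

We claim that $\mathcal S$ is an extension of $U$ by $m_1$, the $\kappa_j$ and the $Y_l$. All conditions are affine in these variables. The two tests at $X_i$ imply
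$$\ell_j(X_i)<Y_{2i-1}<Y_{2i}<\ell_{j'}(X_i).$$
Around a cycle, the differences $\ell_{j'}(X_i)-\ell_j(X_i)$ sum to its weight. Hence $\mathcal S$ projects into $U$.

Conversely, fix a point of $U$ and start with $m_1=0$. Choose the $\kappa_j$ so that the differences on each cycle are all equal, and hence positive. Choose the $Y_l$ so that all tests hold and $Y_{2i-1}<Y_{2i}$ for $1\le i\le M$.

Associate $Y_0$ with $X_0$, and $Y_{2i-1},Y_{2i}$ with $X_i$ for $1\le i\le M$. Associate $Y_{2M+1}$ with $X_{M+1}$, and $Y_{2M+2}$ with $X_{M+3}$. Add a constant $C$ to every slope, and add $C$ times the associated abscissa to each $Y_l$. This preserves the tests. For large $C$, the slopes are positive and the $Y_l$ increase. ∎

## 4. From staircases to polygons

Fix a program. Take the cyclically ordered labels
$$\bar c,\ c_\infty,\ c_I,\dots,c_0,\ \mathcal Y_n,\dots,\mathcal Y_1,\ d_0,\dots,d_K,\ d_\infty,\ \bar d,\ \mathcal X_1,\dots,\mathcal X_n,\tag{3}$$
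with the following blocks.

- $\mathcal Y_j$ lists a pair $y_\tau,z_\tau$ for each $\mathsf A_j$-test $\tau$, then a label $y_j$, then a pair $z_\tau,y_\tau$ for each $\mathsf B_j$-test $\tau$.
- $\mathcal X_j$ lists a label $x_\tau$ for each $\mathsf A_j$-test, then a label $x_j$, then a label $x_\tau$ for each $\mathsf B_j$-test.

We also number the labels $1,\dots,N$, in a different order. Start with $c_\infty,d_\infty,c_0$. Continue with $d_0,\bar c,\bar d$ and all $x_j,y_j$. Then read the program: a move $\mathsf X$ adds the next $c_i$, a move $\mathsf Y$ adds the next $d_l$, and a test $\tau$ adds $x_\tau,y_\tau,z_\tau$ in this order.

We identify labels with their numbers. Let $\Pi_k$ be the cycle on $[k]$ induced by (3). For $k\ge4$, let $g_k$ be the edge of $\Pi_{k-1}$ into which $k$ is inserted.

When a test $\tau$ with corner $(i,l)$ is fixed, we write $x,y,z$ for its labels. The edges of $\Pi_x$ not containing $x$ form a path. It contains the edges $e^*,e,g_y,f,f^*$ in this order, where:

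| test | $e^*$ | $e$ | $f$ | $f^*$ |
|---|---|---|---|---|
| $\mathsf B$ | $\bar c\,c_\infty$ | $c_\infty c_i$ | $d_l\,d_{l-1}$ | $d_\infty d_l$ |
| $\mathsf A$ | $\bar d\,d_\infty$ | $d_\infty d_l$ | $c_i\,c_{i-1}$ | $c_\infty c_i$ |

Call the edges from $e$ to $f$, inclusive, *seen*, and the other edges of the path *unseen*. Note that $z$ is inserted next to $y$, on the same side of the chord $xy$ as $e$.

Let $p$ be a polygon with cyclic order (3). For an edge $\varepsilon$ of the path, let $L_\varepsilon$ be a linear functional that vanishes on $\varepsilon$ and is positive at $p_x$. Put
$$\rho(\varepsilon)=L_\varepsilon(p_y)/L_\varepsilon(p_x).$$
Define $\mathcal P$ as the set of polygons with $p_1=(0,-1,0)$, $p_2=(-1,0,0)$, $p_3=(0,0,1)$ and
$$\rho(e)<\rho(f^*)\quad\text{for every test.}\tag{4}$$

### A chart

Keep $p_{c_\infty}$ and $p_{d_\infty}$ as above, and let $p_{c_0}$ be any vector with positive last coordinate. Call the labels from $c_I$ to $d_K$ in (3) *near*, and those from $\bar d$ around to $\bar c$ *far*. Writing out the determinants shows that $p$ is a polygon exactly when the following hold.

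- Near vectors are positive multiples of vectors $(X,Y,1)$, and far vectors are negative multiples. We represent both by the points $(X,Y)$.
- In the order (3), the near points run strictly up and to the left, and so do the far points.
- The near chain is strictly concave and the far chain is strictly convex.
- Every far point is strictly above and to the right of every near point.

Put $X_i=X(c_i)$ and $Y_l=Y(d_l)$. Lines through $c_\infty$ are vertical and lines through $d_\infty$ are horizontal.

As $\rho$ increases from $0$ to $\infty$, the point represented by $p_y-\rho p_x$ traverses the segment from $y$ to $x$. It meets the line of an edge $\varepsilon\neq g_y$ at $\rho=\rho(\varepsilon)$. Thus **(4) says that the line $yx$ passes its test at the point $(X_i,Y_l)$.**

Such a corner point $w$ lies below the line $yx$ exactly when $\operatorname{slope}(y,w)<\operatorname{slope}(w,x)$. This gives the following monotonicity property.

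**(Mon)** Passing above a corner is preserved when either endpoint is replaced by a later point of its block. Passing below is preserved when either endpoint is replaced by an earlier one.

**Proposition 5.** $\mathcal P\approx\mathcal S$.

*Proof.* Letting $p_3$ vary in its half-space multiplies $\mathcal P$ by that half-space, up to a coordinate change. Call the result $\mathcal P'$.

For $p\in\mathcal P'$, let $\ell_j$ be the line $y_jx_j$. The chart shows that the slopes of these lines are positive and increasing. By (Mon), each test $\tau$ of line $j$ is passed by $y_\tau x_j$ and by $\ell_j$. So we obtain a point of $\mathcal S$. We now rebuild $\mathcal P'$ from $\mathcal S$ by extensions.

First choose $y_1,\dots,y_n$ successively on their lines, with the abscissa as parameter. Require that $X(y_j)<X_0$, that $Y(y_j)<Y_0$, and that the chain so far runs down and to the right and is strictly concave. Also require
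$$\ell_j>\ell_{j+1}>\dots>\ell_n\quad\text{at }X(y_j).\tag{5}$$
This holds on $\mathcal P'$. Indeed, $y_k$ lies above $\ell_{k+1}$, so $\ell_k>\ell_{k+1}$ at $X(y_k)$ and at every smaller abscissa.

All these conditions are affine in the parameter. They can be met by taking $y_1$ far to the left and, thanks to (5), taking $X(y_{j+1})$ slightly larger than $X(y_j)$.

Choose $x_1,\dots,x_n$ in the same way with the plane rotated by $180^\circ$, subject to $X(x_j)>X_I$ and $Y(x_j)>Y_K$.

Next choose $c_0,\dots,c_I$ successively on the lines $X=X_i$, and $d_0,\dots,d_K$ on the lines $Y=Y_l$, continuing the concave chain. The conditions are affine in the free coordinate. They hold for $c_i$ sufficiently low and $d_l$ sufficiently far left. Then adjoin the positive scale factors of all the chosen vectors.

Now insert the vectors $p_{y_\tau}$, requiring that $y_\tau x_j$ pass $\tau$. On each side of $y_j$ insert the outermost ones first, so that each new vector is adjacent to $p_{y_j}$. The test is a determinant inequality, linear in the new vector, and it holds close to $p_{y_j}$. Insert the $p_{x_\tau}$ likewise, requiring that $y_\tau x_\tau$ pass $\tau$.

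Finally insert $\bar c,\bar d$ and the $z_\tau$, subject only to convexity. The result is $\mathcal P'$. ∎

**Lemma 6.** *If $p\in\mathcal P$, then for every test, $\rho(\varepsilon)<\rho(\varepsilon')$ whenever $\varepsilon$ is seen and $\varepsilon'$ is unseen.*

*Proof.* First, $\rho$ strictly increases along the path as one moves away from $g_y$. To see this, let $\varepsilon,\varepsilon'$ be consecutive edges with common vertex $a$. The functional
$$L_\varepsilon/L_\varepsilon(p_x)-L_{\varepsilon'}/L_{\varepsilon'}(p_x)$$
vanishes on the chord $xa$ and is negative on the side containing $\varepsilon$. If $y$ lies on that side, then $\rho(\varepsilon)<\rho(\varepsilon')$.

In view of (4), it remains to prove $\rho(f)<\rho(e^*)$.

Consider a $\mathsf B_j$-test. By (P2) and (Mon), its segment $yx$ passes above the corner $(X_{I-2},Y_{K-1})$ of the last $\mathsf A_j$-test. So it reaches the height $Y_{l-1}\le Y_{K-1}$ before it meets the line $X=X(\bar c)$ of $e^*$. At that height it is to the right of $d_{l-1}$, so it has already crossed the descending line of $f$.

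For an $\mathsf A_j$-test, the segment passes below $(X_I,Y_K)$. So it reaches the abscissa $X_{i-1}$ before it meets the line $Y=Y(\bar d)$ of $e^*$. There it is above $c_{i-1}$, so it has already crossed the line of $f$. ∎

## 5. The sphere

### 5.1 Construction

Call a label *full* unless it is some $y_\tau$. We define triangulations $T_k$ of $\Pi_k$, starting with $T_3=\{123\}$. For $k\ge4$, put
$$D_k=\begin{cases}T_{k-1}&\text{if $k$ is full},\\ \{x\varepsilon:\varepsilon\text{ seen}\}&\text{if $k$ is the label $y$ of a test}.\end{cases}$$
Obtain $T_k$ from $T_{k-1}$ by removing $D_k$ and adding $k\varepsilon$ for each boundary edge $\varepsilon\ne g_k$ of $D_k$.

For full $k$, the triangulation $T_k$ is the fan with apex $k$. In particular $D_y\subset T_x$. Each $D_k$ is a disc with $g_k$ on its boundary.

Call $123$ and the triangles $jg_j$, for $j\geq4$, *initial*. With two new vertices $u,v$, let $\Sigma_k$ have the following facets:

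- **(a)** $u\sigma$, for the initial triangles $\sigma\subset[k]$;
- **(b)** $j\sigma$, for $4\le j\le k$ and $\sigma\in D_j$;
- **(c)** $v\sigma$, for $\sigma\in T_k$;
- **(d)** $uv\varepsilon$, for the edges $\varepsilon$ of $\Pi_k$.

The complex $\Sigma_3$ is the boundary of a 4-simplex. One obtains $\Sigma_k$ from $\Sigma_{k-1}$ by replacing the 3-ball $v*(D_k\cup\{ug_k\})$ with the cone from $k$ over its boundary. Hence
$$\Sigma:=\Sigma_N$$
is a simplicial 3-sphere, computable in polynomial time.

The facets (b) are the quadrilaterals of a sequence of diagonal *flips*, starting from the triangulation by initial triangles. In *step* $j$, root the dual tree of $D_j$ at the triangle containing $g_j$, and process parents before children. Suppose that $\sigma=abc$ is entered through the side $ab$, which is $g_j$ for the root. Then the flip $j\sigma$ *removes* $jab,abc$ and *creates* $jac,jbc$. After step $j$, the triangulation consists of $T_j$ and the triangles $kg_k$ with $k>j$.

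### 5.2 Realizations as moving heights

We normalize $\mathcal C(\Sigma)$ using the facet $u123$ and the vertex $v$. In $\mathbb R^3\times\mathbb R\times\mathbb R$, write
$$u=(0,0,1),\qquad v=(0,1,0),\qquad i=(p_i,s_i,t_i),$$
with $p_1,p_2,p_3$ as in $\mathcal P$ and $s_i=t_i=0$ for $i\le3$. The facets (d) say precisely that $p$ is a polygon with cyclic order (3). Assume this from now on.

For a *time* $\lambda\in[0,1]$, define the heights
$$h_i(\lambda)=(1-\lambda)s_i+\lambda t_i.$$
For a triangle $\sigma$, let $A^\lambda_\sigma$ be the linear function with $A^\lambda_\sigma(p_i)=h_i(\lambda)$ for $i\in\sigma$. Put
$$\delta_\sigma(i,\lambda)=h_i(\lambda)-A_\sigma^\lambda(p_i).$$
This is affine in $\lambda$ and linear in $(s,t)$. Call $\sigma$ *lower on $[k]$ at time $\lambda$* if $\delta_\sigma(i,\lambda)>0$ for all $i\in[k]\setminus\sigma$. A triangulation is lower if all its triangles are.

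The functional $(1-\lambda)s+\lambda t-A^\lambda_\sigma(p)$ vanishes on $\sigma$. It takes the value $\lambda$ at $u$ and $1-\lambda$ at $v$. Hence, in the configuration $\{u,v\}\cup[k]$:

- $u\sigma$ is a facet if and only if $\sigma$ is lower at time $0$;
- $v\sigma$ is a facet if and only if $\sigma$ is lower at time $1$;
- $j\sigma$ is a facet if and only if $\delta_\sigma(j,\cdot)$ is nonconstant and has a zero in $(0,1)$ at which $\delta_\sigma(i,\cdot)>0$ for all $i\notin j\sigma$.

We call this zero the *time* of the flip $j\sigma$. Heights on $[k]$ are *admissible* if the tetrahedra (a) and (b) of $\Sigma_k$ are facets of $\{u,v\}\cup[k]$. Let $\omega_k<1$ be the largest time of a flip in steps $4,\dots,k$, and put $\omega_3=0$.

Crossing chords $ab,cd$ satisfy a relation $\alpha p_a+\beta p_b=\gamma p_c+\gamma' p_d$ with positive coefficients. We say that $ab$ is *below* $cd$ at a given time if $\alpha h_a+\beta h_b<\gamma h_c+\gamma'h_d$. A side of a lower triangle is below every chord that crosses it.

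**Lemma 7.** *Let the heights on $[k]$ be admissible. A triangle removed by a flip is lower just before the time of that flip, and never afterwards. A triangle created by a flip is lower just after its time, and never before. Consequently:*

1. *If one flip creates a triangle that another removes, the first has the smaller time, and the triangle is lower in between.*
2. *For $\sigma\in D_j$, the function $\delta_\sigma(j,\cdot)$ is strictly decreasing.*
3. *If $T_k$ is lower on $[k]$ at a time $\nu>0$, then $\nu>\omega_k$.*

*Proof.* At the time of a flip, its two diagonals exchange their vertical order, and all other points are strictly above their common plane. So the two triangles on one diagonal are lower just before that time and never afterwards. The reverse holds for the other two. We must identify the pairs, and we use induction along the flip sequence.

The times at which a given triangle is lower form an interval. For a triangle about to be removed, this interval begins at $0$ if the triangle is initial. Otherwise it begins, by induction, at the time of the flip that created it.

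The time of the present flip is an endpoint of this interval. Two distinct facets containing the same triangle have different hyperplanes, hence different times. So the present time is the right endpoint, as claimed.

Statements 1 and 2 follow. For 3, a flip of largest time creates triangles that are not removed again, and these belong to $T_k$. ∎

**Lemma 8.** *In every realization of $\Sigma$, the following hold at all times $\lambda\in(\omega_k,1]$.*

1. *If an edge $\varepsilon'$ of $T_k$ crosses an edge $\varepsilon$ of $T_j$ with $j<k$, then $\varepsilon'$ is below $\varepsilon$.*
2. *If $k$ is full, then $T_k$ is lower on $[k]$.*

*Proof.* 1. Choose triangles $\sigma\in T_j$ and $\sigma'\in T_k$ with sides $\varepsilon$ and $\varepsilon'$. Their interiors intersect. Pick a common interior point on no chord, and follow the triangle containing it through the flips. By Lemma 7, $\sigma$ is removed no later than the time $\lambda_0\le\omega_k$ at which $\sigma'$ is created.

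Thus $\varepsilon$ is below $\varepsilon'$ at some time before $\lambda_0$, and $\varepsilon'$ is below $\varepsilon$ just after $\lambda_0$. The comparison is affine in time, so it does not change again.

2. By the local criterion for convexity, it suffices to show that every diagonal $ki$ of the fan is below the chord $i^-i^+$, where $i^\pm$ are the neighbours of $i$ in $\Pi_k$.

Let $j=\max(i^-,i^+,3)<k$. If $j$ is full, then $i^-i^+$ is an edge of $T_j$. If $j$ is some $y$, then $i^-,i^+$ have distance at most two in $\Pi_y$. The edge $g_y$ and both adjacent edges are seen, so again $i^-i^+$ is an edge of $T_j$. Now apply part 1. ∎

## 6. The realization space of the sphere

For a fixed test and an edge $\varepsilon$ of its path, put
$$F(\varepsilon,\lambda)=\delta_{x\varepsilon}(y,\lambda).$$

**Lemma 9.** *Fix a time at which $T_x$ is lower on $[x]$, and omit it from the notation.*

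1. *$F(\varepsilon)$ strictly increases as $\varepsilon$ moves away from $g_y$.*
2. *Let $aa'$ and $bb'$ be edges of the path, with $x,a,a',y,b',b$ distinct and in cyclic order (in either direction). Suppose that $a'b$ is below $ab'$. Then*
$$\rho(bb')\le\rho(aa')\quad\Longrightarrow\quad F(bb')<F(aa').$$

*Proof.* 1. For consecutive edges $\varepsilon,\varepsilon'$, the function $A_{x\varepsilon}-A_{x\varepsilon'}$ vanishes on the common side of the two triangles. It is positive on the side containing $\varepsilon$. Evaluate it at $p_y$.

2. Let $G=A_{xbb'}-A_{xaa'}$. Then $G(p_x)=0$ and $G(p_b)>0$. We must show that $G(p_y)>0$.

The relation between the crossing chords $a'b$ and $ab'$ gives a vector
$$w=\alpha'p_{a'}-\alpha p_a=\beta'p_{b'}-\beta p_b$$
with $\alpha,\alpha',\beta,\beta'>0$. Since $a'b$ is below $ab'$,
$$G(w)=(\alpha h_a+\beta'h_{b'})-(\alpha'h_{a'}+\beta h_b)>0.$$

Write $p_y=\gamma_1p_x+\gamma_2w+\gamma_3p_b$. The points $y$ and $b'$ lie on the same side of $xb$, so $\gamma_2>0$. Applying $L_{bb'}$ gives $\gamma_1=\rho(bb')$. Applying $L_{aa'}$ then gives
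$$\gamma_3=\bigl(\rho(aa')-\rho(bb')\bigr)\frac{L_{aa'}(p_x)}{L_{aa'}(p_b)}\ge0.$$
Hence $G(p_y)>0$. ∎

The next proposition is the key step.

**Proposition 10.** *In every realization of $\Sigma$, the polygon $p$ lies in $\mathcal P$. Moreover, for every test there is a time $\mu\in(0,1)$ such that:*

- **(M1)** *at time $\mu$, $T_{x-1}$ is lower on $[x-1]$ and $T_x$ is lower on $[x]$;*
- **(M2)** *$F(\varepsilon,\mu)<0$ for seen $\varepsilon$, and $F(\varepsilon,\mu)>0$ for unseen $\varepsilon$.*

*Proof.* Fix a test and put $r=x-1$. By (P1), $r$ is some $z_{\tau'}$, or $c_i$ for a $\mathsf B$-test, or $d_l$ for an $\mathsf A$-test. So $r$ is full, and both edges of $\Pi_x$ at $r$ are seen.

**Step 1: the last flip.** We claim that every flip in the steps up to $y$, other than $yxe$ and $yxf$, creates a triangle that another flip in these steps removes.

This holds for the steps before $x$, because no triangle within $[x-1]$ survives step $x$. It also holds for any flip whose triangle has a child in the rooted dual tree. In step $y$, the only childless triangles are $xe$ and $xf$. In step $x$, a childless triangle is an end triangle of the fan $T_r$. It contains a polygon edge $rr'\ne g_x$, and its flip creates $xrr'\in D_y$. This proves the claim.

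By Lemma 7, $\omega:=\omega_y$ is the larger of the times of $yxe$ and $yxf$. Moreover $\omega>\omega_x$, and
$$\max\{F(e,\omega),F(f,\omega)\}=0.\tag{6}$$
By Lemma 8, $T_x$ is lower on $[x]$ at time $\omega$.

**Step 2: the role of $z$.** The two triangles of $T_y$ on the chord $xy$ are created by the flips $yxe$ and $yxf$. The vertex $z$ is inserted on the $e$-side of this chord. So in the dual tree of $T_y$, the path from the root of step $z$ to $xf^*$ passes through both triangles.

Flip times increase from parent to child by Lemma 7. Hence $xf^*$ is removed after time $\omega$. It was created by time $\omega_x<\omega$, so it is lower at time $\omega$. Thus
$$F(f^*,\omega)>0.\tag{7}$$

**Step 3: the test inequality.** We treat a $\mathsf B$-test. For an $\mathsf A$-test, exchange $c$ with $d$ and $i$ with $l$.

Take $(a,a',b',b)=(c_\infty,c_i,d_l,d_\infty)$. These four labels are full, and $c_i$ is the largest by (P1). By Lemma 8, $a'b$ is below $ab'$ at time $\omega$. By (6) and (7), $F(e,\omega)<F(f^*,\omega)$. Lemma 9 therefore forces $\rho(e)<\rho(f^*)$.

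This holds for every test, so $p\in\mathcal P$.

**Step 4: the time $\mu$.** Now that $p\in\mathcal P$, Lemma 6 gives $\rho(f)<\rho(e^*)$. Again for a $\mathsf B$-test, take $(a,a',b',b)=(\bar c,c_\infty,d_{l-1},d_l)$. These labels are full and $d_l$ is the largest, so $a'b$ is below $ab'$ at time $\omega$.

Lemma 9 gives $F(e^*,\omega)>F(f,\omega)$ and $F(e^*,\omega)>F(e,\omega)$. By (6), $F(e^*,\omega)>0$.

Together with (6), (7) and Lemma 9(1), this shows that $F(\cdot,\omega)$ is nonpositive on seen edges and positive on unseen edges. For seen edges, $F$ strictly decreases in time. So (M2) holds for $\mu$ slightly larger than $\omega$. Condition (M1) holds by Lemma 8. ∎

**Proposition 11.** $\mathcal C(\Sigma)\approx\mathcal P$.

*Proof.* Let $\mathcal C^+$ consist of the realizations together with one time $\mu\in(0,1)$ per test satisfying (M1) and (M2). These conditions are affine in $\mu$. By Proposition 10, $\mathcal C^+$ is an extension of $\mathcal C(\Sigma)$.

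We now build $\mathcal C^+$ from $\mathcal P$. Adjoin the pairs $(s_k,t_k)$ for $k=4,\dots,N$ in order, and adjoin the time $\mu$ of each test just before $(s_x,t_x)$. Impose the following conditions.

1. With $(s_k,t_k)$: the heights on $[k]$ are admissible. If $k$ is full, then $T_k$ is also lower on $[k]$ at time $1$.
2. With $\mu$: we have $0<\mu<1$, and $T_{x-1}$ is lower on $[x-1]$ at time $\mu$.
3. With $(s_x,t_x)$, in addition: $T_x$ is lower on $[x]$ at time $\mu$, and
$$A^\mu_{x\varepsilon}(p_y)>A^\mu_{x\varepsilon'}(p_y)\quad\text{for all seen $\varepsilon$ and unseen $\varepsilon'$}.\tag{8}$$
4. With $(s_y,t_y)$, in addition: (M2) holds.

All these conditions hold on $\mathcal C^+$, by Lemma 8 and because (M2) implies (8). Conversely, since $N$ is full, together they define $\mathcal C^+$. It remains to show that each step is an extension.

**The conditions are affine in the new variables.** This needs checking only for admissibility. By Lemma 7(2), admissibility on $[k]$ is equivalent to the following inequalities:

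- $\delta_\sigma(i,0)>0$ for each initial $\sigma\subset[k]$ and each $i\in[k]\setminus\sigma$;
- for each flip $j\sigma$ with $j\le k$, both $\delta_\sigma(j,0)>0>\delta_\sigma(j,1)$ and
$$\delta_\sigma(j,0)\,\delta_\sigma(i,1)-\delta_\sigma(j,1)\,\delta_\sigma(i,0)>0\qquad(i\in[k]\setminus j\sigma).$$

In the last inequality $k\notin\sigma$, and at most one of $i,j$ equals $k$. So it is affine in $(s_k,t_k)$. The only denominators are determinants of triples of the $p_i$, and these do not vanish.

**The fibres are nonempty.** For $\mu$, the label $x-1$ is full, so any time slightly less than $1$ works.

Now consider $(s_k,t_k)$. There is a time $\nu\in(0,1)$ at which $T_{k-1}$ is lower on $[k-1]$. If $k-1$ is full, take $\nu$ close to $1$. If $k-1$ is some $y$, take $\nu=\mu$. Indeed, by (M2) the lifted point $y$ is then beyond exactly the lower facets in $D_y$, so the new lower hull is $T_y$.

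For any such $\nu$, Lemma 7 gives $\nu>\omega_{k-1}$. For any fixed $H$, put
$$h_k(\lambda)=H-C(\lambda-\nu),\qquad C\to+\infty.\tag{9}$$
The heights on $[k]$ are admissible for large $C$, for three reasons.

- At time $0$ and at all earlier flip times, $h_k\to+\infty$. So the old tetrahedra (a) and (b) remain facets.
- The triangle $kg_k$ becomes lower at time $0$, because all other points lie on the opposite side of $g_k$ from $k$.
- For $\sigma\in D_k$, the zero of $\delta_\sigma(k,\cdot)$ tends to $\nu$, where $\sigma$ is lower on $[k-1]$. So $k\sigma$ becomes a facet.

Also $h_k(1)\to-\infty$, so the fan with apex $k$ becomes lower at time $1$. This proves condition 1.

If $k=x$, choose $\nu$ slightly smaller than $\mu$, which condition 2 allows. Then $h_x(\mu)\to-\infty$, so $T_x$ becomes lower at time $\mu$. Moreover
$$A^\mu_{x\varepsilon}(p_y)=\rho(\varepsilon)\,h_x(\mu)+O(1),$$
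so (8) follows from Lemma 6.

If $k=y$, choose $\nu=\mu$. By (8), we can choose $H$ smaller than all the seen values $A^\mu_{x\varepsilon}(p_y)$ and larger than all the unseen ones. Then (9) satisfies (M2). ∎

## 7. Proofs of Theorem 1 and Corollary 2

*Proof of Theorem 1.* For $d=4$, equation (1) and Propositions 11, 5 and 4 give
$$\mathcal R(\Sigma)\approx\mathcal C(\Sigma)\approx\mathcal P\approx\mathcal S\approx V.$$

To raise the dimension, pass from a sphere $\Sigma$ to its one-point suspension $\Sigma'$ at a vertex $v$. It has one new vertex $v'$. Its facets are $v'G$ for all facets $G$ of $\Sigma$, and $vG$ for those with $v\notin G$.

Place $v'$ at the last unit vector. The facets $v'G$ say that the projection along $v'$ realizes $\Sigma$. The facets $vG$ impose strict linear inequalities on the last coordinates. These are solved by giving $v$ the last coordinate $-1$ and all other old vertices $0$, and then subtracting a linear function to normalize. So $\mathcal C(\Sigma')$ is an extension of $\mathcal C(\Sigma)$. Repeat this $d-4$ times. ∎

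*Proof of Corollary 2.* 1. Realize the complex inside a simplex with barycentric coordinates $w_i$. It is the zero set of the nonnegative polynomial $\Phi=\sum_G\prod_{i\in G}w_i$, where $G$ ranges over the nonfaces.

By the triangulation theorem for semialgebraic functions [BCR], the subset $\{\Phi<\epsilon\}$ of the simplex deformation retracts onto the complex for small rational $\epsilon>0$. This subset is a manifold with boundary, so it is homotopy equivalent to its interior $\{\Phi<\epsilon,\ w_i>0\}$. Apply Theorem 1 to that interior.

2. Membership in $\exists\mathbb R$ follows from the facet conditions of Section 2. Feasibility of strict polynomial inequalities is $\exists\mathbb R$-hard, already for the quadratic systems describing uniform planar order types [M, Sho]. Theorem 1 gives the reduction.

3. Use the system $w_0>2$ and $w_{i+1}>w_i^2$ for $0\le i<r$. Every stage of Sections 3 and 4 has size $O(r)$, so the sphere has $O(r)$ vertices.

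Each realization yields a solution with $w_r>2^{2^r}$. Here $w_r=(\xi-\xi')/\xi_0$, and $\xi,\xi',\xi_0$ are differences of abscissas $X(c_i)$. This expression is invariant under a common affine change of the abscissas. Up to such a change,
$$X(c_i)=\frac{\det(u,v,c_\infty,c_0,c_i)}{\det(u,v,c_\infty,d_\infty,c_i)}$$
in homogeneous coordinates. For $d>4$, include the suspension vertices in both determinants.

If all coordinates are integers of absolute value at most $B$, then $w_r$ is therefore a quotient of integers of absolute value at most $(2B)^{O(1)}$. The bound follows. ∎

## 8. Proof of Theorem 3

Let $\Delta$ be the complex generated by the facets (a) and (b) of $\Sigma$. These are the facets not containing $v$. Given $p\in\mathcal P$, we realize $\Delta$ as a Delaunay triangulation.

**Choice of an affine chart.** By Lemma 6, we can choose for each test a number $\theta$ strictly between the seen and the unseen values of $\rho$.

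Let $\psi$ be a linear functional that vanishes at $p_{c_0}$ and is positive on all other $p_i$. For each test, $\psi$ is a positive combination of the functionals $L_\varepsilon$ of the two edges of $\Pi_x$ at $c_0$. Both edges are seen, so $\psi(p_y)<\theta\,\psi(p_x)$. Perturb $\psi$ to be positive on all $p_i$, keeping these inequalities.

Replace each $p_i$ by $p_i/\psi(p_i)$, and rescale each $\theta$ by the same factor as the corresponding $\rho$. We obtain a convex polygon with vertices $\pi_i\in\mathbb R^2$ such that, for every test,
$$\theta>1,\qquad \rho(\varepsilon)<\theta<\rho(\varepsilon')\quad(\varepsilon\text{ seen},\ \varepsilon'\text{ unseen}).$$

**Choice of heights.** We choose points $P_k=(\pi_k,h_k)$, starting with $h_1=h_2=h_3=0$ and $h_4=-1$. For the points $P_1,\dots,P_k$ we maintain three properties:

- the lower facets of their convex hull form $T_k$;
- the upper facets are the initial triangles in $[k]$;
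- their Delaunay tetrahedra are the facets (b) of $\Sigma_k$.

By the beneath-beyond rule, applied to the convex hull and to its lift to the paraboloid, it suffices that $P_k$ satisfy two conditions. It must lie beyond the facets in $D_k$ and beneath all other facets. It must also lie strictly outside the circumspheres of all earlier tetrahedra. For full $k$, any sufficiently negative $h_k$ works.

For a test, choose $h_x=-H$ and $h_y=-\theta H$ together, with $H\to\infty$. The height of $P_y$ over the plane of $x\varepsilon$ is
$$H(\rho(\varepsilon)-\theta)+O(1),$$
which has the required sign. The old upper planes are fixed, and the height of the plane of $xg_x$ at $\pi_y$ tends to $+\infty$. So $P_y$ is beneath all upper facets. It also leaves all the fixed circumspheres.

It remains to check the circumsphere of $x\sigma$ for $\sigma\in T_{x-1}$. Its equation is
$$|\pi|^2+h^2-B_\sigma(\pi)-\kappa\,(h-A_\sigma(\pi))=0,$$
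where the affine functions $A_\sigma$ and $B_\sigma$ interpolate $h$ and $|\pi|^2+h^2$ on $\sigma$. Substituting $P_x$ gives $\kappa=-H+O(1)$. At $P_y$, the left side is
$$\theta(\theta-1)H^2+O(H)>0.$$
So $P_y$ is outside this sphere too.

Finally, place $u$ high above the centroid of the polygon. It is beyond exactly the upper facets and outside all circumspheres. The Delaunay triangulation is now $\Delta$, and the boundary complex of the convex hull is the link of $v$ in $\Sigma$. Inverse stereographic projection, with $v$ as the pole, gives an inscribed realization of $\Sigma$.

**Complexity.** We have shown that if $V\ne\emptyset$, then $\Delta$ is Delaunay and $\Sigma$ is inscribable. If $\Sigma$ is inscribable, then $V\neq\emptyset$ by Theorem 1. If $\Delta$ is Delaunay, lift the points to the sphere, add the pole $v$, and pull $v$ slightly outwards. This gives a polytope with boundary $\Sigma$, so again $V\ne\emptyset$.

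Both problems are therefore $\exists\mathbb R$-hard. They lie in $\exists\mathbb R$, since in fixed dimension they are described by polynomially many polynomial conditions of bounded degree.

**The retract.** Let $\mathcal I$ be the space of inscribed realizations. Taking the edge figure of $uv$ gives a continuous map $\mathcal I\to\mathcal P$, by Proposition 10.

Choose a finite complex $Z$ and a homotopy equivalence $\phi:Z\to\mathcal P$. The choices of $\theta$, and then of $\psi$, are subject to strict linear inequalities, so they can be made continuously over $Z$. By compactness, the large constants can be chosen uniformly. This gives a continuous map $Z\to\mathcal I$.

The edge figure of $uv$ in these realizations is the configuration of vectors $P_i-u$, up to a linear map and positive scalings that vary continuously. As the height of $u$ tends to infinity, the normalized configuration tends, uniformly on $Z$, to the polygon $(\pi_i,1)$. The set $\mathcal P$ is open, and rescaling the vectors gives a homotopy within it. So for $u$ high enough, the composite $Z\to\mathcal I\to\mathcal P$ is homotopic to $\phi$. Thus $\mathcal P$, and hence $V$, is a homotopy retract of $\mathcal I$. ∎
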